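# SYMPLECTOMORPHIC KODAIRA FIBRATIONS THAT ARE NOT DEFORMATION EQUIVALENT

Claude

*Autonomous unpublished manuscript*

ABSTRACT. We show that the deformation class of a Kodaira fibration is not determined by its underlying surface bundle, even up to complex conjugation. We construct surface bundles, with fixed fiber genus and with Euler number $\chi\to\infty$, each carrying at least $\chi^{c\chi}$ deformation classes of Kodaira fibrations. These surfaces are infinitesimally rigid, and their canonical symplectic structures are isomorphic.

## 0. INTRODUCTION

A Kodaira fibration is a smooth morphism $f:X\to B$ from a complex projective surface to a curve whose fibers are connected and not all isomorphic. The base and the fibers have genus at least two. Hence $X$ is aspherical, and one expects its topology to control its moduli. This expectation is correct for the closest relatives of Kodaira fibrations, the surfaces isogenous to a product of curves of genus at least two. By a theorem of Catanese [Ca1, Ca2], those with given fundamental group and Euler number form either one deformation class or two classes exchanged by complex conjugation.

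The question we study is whether the same holds for Kodaira fibrations. We will show that it does not, and that the number of deformation classes on one bundle can grow faster than any exponential in the Euler number.

The examples cannot be distinguished symplectically either. When $K_X$ is ample, the Kähler forms in the class $c_1(K_X)$ form a convex set, so by Moser's theorem they are all isotopic. The resulting symplectic structure is called the *canonical symplectic structure* of $X$ [Ca3]. Our result is the following.

**Main Theorem.** *There are a Kodaira fibration $X\to B$ and a positive integer $\delta$ with the following property. For every odd $d\ge 3$ there are at least*

$$\frac{2\,(d-1)!}{\delta\, d(d+1)}$$

*connected étale coverings $B'\to B$ of degree $d$ such that the Kodaira fibrations $X'=X\times_BB'$*

1. *have ample canonical class and satisfy $H^1(X',T_{X'})=0$;*
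2. *are pairwise not deformation equivalent as complex surfaces;*
3. *are all isomorphic as oriented surface bundles;*
4. *have isomorphic canonical symplectic structures.*

The proof rests on finding a fibration with two properties that pull in opposite directions. The first is that $X$ is rigid and stays rigid after every étale base change. The second is that the monodromy of $X$ is trivial on a pair of pants $P\subset B$. We obtain $X$ as a double cover of a product $B\times F$, branched along the graphs of six maps $B\to F$. Five of the maps differ by automorphisms of $F$, which prevents $F$ from moving. The sixth is ramified at different points from the other five, which prevents $B$ from moving. The same ramification allows all six maps to fold a closed geodesic of $B$ onto disjoint arcs, and this is the source of the trivial monodromy.

We then deform the canonical symplectic form so that it becomes a product over $P$. Given a covering of $B$, we cut out the part over $P$ and glue in another covering of $P$ with the same underlying surface. This does not change the symplectic manifold. There are factorially many ways to do it, and only boundedly many of them can give the same complex surface.

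We now recall the earlier work. Diffeomorphic surfaces that are not deformation equivalent were first found by Manetti [Man], in arbitrarily large number, and Catanese [Ca3] showed that they are canonically symplectomorphic. Catanese and Wajnryb [CW] gave simply connected diffeomorphic examples. These surfaces are abelian covers of rational surfaces. The aspherical examples of Kharlamov–Kulikov [KK] and Catanese [Ca2] are pairs of complex conjugate surfaces.

For Kodaira fibrations, the known results are on the side of uniqueness. Over a fixed Riemann surface a Kodaira fibration is determined by its monodromy [IS]. Kas [Kas] described the small deformations of Kodaira's original examples, and Jost–Yau [JY] proved a strong rigidity theorem for them. Catanese and Rollenske [CR] described the components of the moduli space formed by their standard Kodaira fibrations, and found rigid ones. To our knowledge, no surface bundle was known to carry more than two deformation classes of Kodaira fibrations. Nor do we know of an earlier superexponential lower bound for the number of deformation classes on one smooth four-manifold.

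Our double covers follow the construction of Kodaira and Atiyah [Kod, Ati]. The idea of obtaining rigidity from fixed point free automorphisms of a triangle curve is due to Catanese and Rollenske [CR]. In the symplectic part we use Thurston's method [Thu] of adding a large area form from the base.

The paper is organized as follows. Section one gives a criterion for the rigidity of a double cover of a product of curves. In section two we state two key Lemmas and derive the Main Theorem from them. These Lemmas are proved in section three. The Appendix contains two elementary facts about coverings and permutations.

## 1. Deformation theory of double covers

In this section we describe the surfaces we will use and prove that they are rigid. All curves are smooth, connected and projective over $\mathbb C$.

### 1.1. Admissible systems.

**Definition 1.1.** *An admissible system consists of two curves $B$ and $F$ of genus at least two and six non-constant morphisms $\varphi_0,\dots,\varphi_5:B\to F$ satisfying the following conditions.*

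1. *The graphs $\Gamma_j\subset B\times F$ of the $\varphi_j$ are pairwise disjoint.*
2. *For $1\le j\le4$ we have $\varphi_j=t_j\circ\varphi_0$ with $t_j\in\operatorname{Aut}(F)$, and the group $G$ generated by the $t_j$ satisfies $H^1(F,T_F)^G=0$.*
3. *The ramification divisors $R_0$ and $R_5$ of $\varphi_0$ and $\varphi_5$ are disjoint, and $\deg(R_0+R_5)<2g(B)-2$.*

The pull back of an admissible system to a connected finite étale covering of $B$ is again admissible.

Put $Z=B\times F$ and $D=\sum\Gamma_j$. Suppose we are given a line bundle $L$ with $L^{\otimes2}\cong\mathcal O_Z(D)$. Let $\rho:X\to Z$ be the associated double cover and let $f:X\to B$ be the projection. Since $D$ is étale over $B$, the morphism $f$ is smooth. Its fibers are double covers of $F$ branched at six points, so they are connected of genus $g=2g(F)+2$. We call such an $f$ an *admissible fibration*. The class of admissible fibrations is closed under connected finite étale base change.

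We write $K_B$ and $K_F$ also for their pull backs to $Z$.

**Lemma 1.2.** *The divisors $K_B+L$ and $K_F+L$ are ample. The canonical class of $X$ is ample, and $f$ is a Kodaira fibration.*

*Proof.* Let $e_j=K_F\cdot\Gamma_j=\deg\varphi_j^*K_F$. By Riemann–Hurwitz, $0<e_j\le K_B\cdot\Gamma_j$. The normal bundle of $\Gamma_j$ is $\varphi_j^*T_F$ and the graphs are disjoint, so $L\cdot\Gamma_j=-e_j/2$. Thus both divisors have positive degree on each $\Gamma_j$.

Let $E\subset Z$ be any other prime divisor. Then $L\cdot E\ge0$. If $E$ is a fiber of one of the projections, then $L\cdot E>0$. Otherwise $K_B\cdot E$ and $K_F\cdot E$ are both positive. So both divisors have positive degree on every prime divisor. They are numerically equivalent to non-zero effective $\mathbb Q$-divisors, so their squares are positive as well. By Nakai's criterion they are ample. Hence so is $K_X=\rho^*(K_B+K_F+L)$.

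Writing $\chi$ for the topological Euler number, we have

$$K_X^2=2(K_Z+L)^2,\qquad \chi(X)=2\chi(Z)+(K_Z+D)\cdot D,\qquad K_Z^2=2\chi(Z).$$

The signature of $X$ is therefore $\frac13(K_X^2-2\chi(X))=-\frac12D^2>0$. If all fibers of $f$ were isomorphic, a finite étale cover of $X$ would be a product of curves and the signature would vanish. $\square$

### 1.2. Rigidity.

**Proposition 1.3.** *If $f:X\to B$ is an admissible fibration, then $H^1(X,T_X)=0$.*

*Proof.* The decomposition of $\rho_*T_X$ under the covering involution is

$$\rho_*T_X=T_Z(-\log D)\oplus(T_Z\otimes L^{-1}).$$

To see this near the ramification locus, write $\rho(w,y)=(z,y)$ with $z=w^2$. The invariant vector fields are generated by $w\partial_w=2z\partial_z$ and $\partial_y$. The anti-invariant ones are generated by $\partial_w=2w\partial_z$ and $w\partial_y$, and $w$ is a local generator of $L^{-1}\subset\rho_*\mathcal O_X$.

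By Lemma 1.2, $T_Z\otimes L^{-1}$ is a direct sum of two anti-ample line bundles. Its $H^1$ vanishes by Kodaira's vanishing theorem.

For the other summand we use the exact sequence

$$0\longrightarrow T_Z(-\log D)\longrightarrow T_Z\longrightarrow\bigoplus_{j=0}^5\varphi_j^*T_F\longrightarrow0,$$

in which $\Gamma_j$ is identified with $B$. The bundles $\varphi_j^*T_F$ have no sections. By the Künneth formula, $H^1(Z,T_Z)=H^1(B,T_B)\oplus H^1(F,T_F)$. Hence $H^1(Z,T_Z(-\log D))$ is the space of pairs $(\xi,\eta)$ in this direct sum such that

$$\varphi_j^*\eta=d\varphi_j(\xi)\in H^1(B,\varphi_j^*T_F),\qquad 0\le j\le5.\tag{1.1}$$

Let $(\xi,\eta)$ be such a pair. For $1\le j\le4$, let $\eta_j=(dt_j)^{-1}(t_j^*\eta)\in H^1(F,T_F)$ be the translate of $\eta$ by $t_j$. Since $\varphi_j=t_j\circ\varphi_0$, the relations (1.1) give

$$\varphi_0^*\eta_j=d\varphi_0(\xi)=\varphi_0^*\eta.$$

The trace splits the inclusion $T_F\to\varphi_{0*}\varphi_0^*T_F$, so $\varphi_0^*$ is injective on $H^1(F,T_F)$. Thus $\eta$ is $G$-invariant, and hence $\eta=0$.

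Now (1.1) gives $d\varphi_0(\xi)=0$ and $d\varphi_5(\xi)=0$. For $j=0,5$, the homomorphism $d\varphi_j$ is isomorphic to the inclusion $T_B\subset T_B(R_j)$. Since $R_0$ and $R_5$ are disjoint, the sequence

$$0\longrightarrow T_B\longrightarrow T_B(R_0)\oplus T_B(R_5)\longrightarrow T_B(R_0+R_5)\longrightarrow0$$

is exact. Its last term has negative degree and so has no sections. The first arrow is therefore injective on $H^1$, and $\xi=0$. $\square$

**Corollary 1.4.** *Let $X$ be the total space of an admissible fibration. Every compact complex surface deformation equivalent to $X$ is isomorphic to $X$.*

*Proof.* We use two standard facts [BHPV, Gie]. First, deformations of minimal surfaces of general type are minimal of general type. Second, their canonical models have a coarse moduli space, which near each point is a finite quotient of the Kuranishi space of the canonical model.

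The surface $X$ is its own canonical model, so by Proposition 1.3 it defines an isolated point of this moduli space. Thus in any smooth proper family over a connected base having $X$ as a fiber, all fibers have canonical model $X$. A minimal surface whose canonical model is smooth coincides with it. $\square$

## 2. Regluing of coverings

In this section we derive the Main Theorem from two key Lemmas, whose proofs are postponed to the next section.

### 2.1. The key Lemmas.

By a pair of pants we mean a compact connected surface of genus zero with three boundary circles. We give these circles the boundary orientation.

**Lemma 2.1.** *There are an admissible fibration $f:X\to B$ and an embedded pair of pants $P\subset B$, with boundary circles $\gamma_1,\gamma_2,\gamma_3$, such that*

1. *$f$ is trivial as a smooth bundle over a neighborhood of $P$;*
2. *there is a homomorphism $\theta:H_1(B,\mathbb Z)\to\mathbb Z$ with $\theta(\gamma_1)=\theta(\gamma_2)=1$.*

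We denote by $\Sigma$ the oriented surface of genus $g$ underlying the fibers.

**Lemma 2.2.** *The data in Lemma 2.1 can be chosen so that $g(B)>g$, and so that $X$ carries a smooth path of symplectic forms $\Omega_t$, $0\le t\le1$, in the class $c_1(K_X)$ with the following properties. The form $\Omega_0$ is Kähler. In some trivialization $f^{-1}(P)\cong P\times\Sigma$, the form $\Omega_1$ is the sum of the pull backs of an area form $\sigma$ on $P$ and an area form $\nu$ on $\Sigma$.*

We fix such data for the rest of this section.

### 2.2. The reglued surfaces.

Let $d\ge3$ be odd. Let $Q$ be the closure of $B\setminus P$, and let $Q_d\to Q$ be the covering of degree $d$ defined by $\theta$ modulo $d$. The values of $\theta$ on the three boundary circles are $1,1,-2$, which are units modulo $d$. So the preimage of each $\gamma_i$ in $Q_d$ is a single circle.

Let $\mathcal C_d$ be the set of pairs $(u,v)$ of $d$-cycles in the symmetric group $S_d$ such that $uv$ is also a $d$-cycle. The group $\pi_1(P)$ is free on two boundary loops whose product is inverse to the third. Thus each $\alpha\in\mathcal C_d$ defines a connected covering $P_\alpha\to P$ of degree $d$, in which the preimage of each $\gamma_i$ is again a single circle.

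Any two connected coverings of a circle of the same degree are isomorphic. We choose such isomorphisms over $\gamma_1,\gamma_2,\gamma_3$ and glue, obtaining a covering

$$p_\alpha:B_\alpha=Q_d\cup P_\alpha\longrightarrow B.$$

The surface $B_\alpha$ is connected, because $P_\alpha$ is connected and every component of $Q_d$ has non-empty boundary. We give $B_\alpha$ the complex structure pulled back from $B$ and put

$$X_\alpha=X\times_BB_\alpha.$$

This is an admissible fibration over $B_\alpha$ and an étale cover of $X$.

**Lemma 2.3.** *For any $\alpha,\beta\in\mathcal C_d$, the surfaces $X_\alpha$ and $X_\beta$ are isomorphic as oriented surface bundles, and their canonical symplectic structures are isomorphic.*

*Proof.* The identity of $Q_d$ extends to an isomorphism between the coverings $p_\alpha$ and $p_\beta$ over a collar neighborhood $Q^+$ of $Q$ in $B$. The surfaces $P_\alpha$ and $P_\beta$ are connected and oriented, and each has three boundary circles and Euler number $-d$. By the classification of surfaces, this isomorphism extends to an orientation preserving diffeomorphism $\psi:B_\alpha\to B_\beta$ that carries $P_\alpha$ to $P_\beta$.

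The area forms $p_\alpha^*\sigma$ and $\psi^*p_\beta^*\sigma$ on $P_\alpha$ agree near the boundary, and both have total area $d\int_P\sigma$. Since $P_\alpha$ is connected, their difference is the differential of a one-form with compact support in the interior. By Moser's argument [Mos], after shrinking $Q^+$ we can correct $\psi$ away from $p_\alpha^{-1}(Q^+)$ so that these two forms are equal.

We define $\Psi:X_\alpha\to X_\beta$ as follows. Over $Q^+$ we put $\Psi(x,b)=(x,\psi(b))$. Over $P$ the two bundles are $P_\alpha\times\Sigma$ and $P_\beta\times\Sigma$, and we put $\Psi=\psi\times\mathrm{id}_\Sigma$. The two definitions agree on the overlap, because $p_\beta\circ\psi=p_\alpha$ there. Hence $\Psi$ is an isomorphism of oriented bundles.

Let $\Omega_{t,\alpha}$ be the pull back of $\Omega_t$ to $X_\alpha$. Then

$$\Psi^*\Omega_{1,\beta}=\Omega_{1,\alpha}.$$

Over $Q^+$ this holds because $\Psi$ commutes with the projections to $X$. Over $P$ it holds because $\Omega_1=\sigma+\nu$ and $\psi$ preserves area.

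Finally, $X_\alpha\to X$ is étale. So $\Omega_{t,\alpha}$ is a path of symplectic forms in the class $c_1(K_{X_\alpha})$ that starts at a Kähler form. By Moser's theorem, $\Omega_{1,\alpha}$ is isotopic to the canonical symplectic form of $X_\alpha$. The same holds for $\beta$, and the Lemma follows. $\square$

Let $\mu:B\to M_g$ be the morphism to the coarse moduli space of curves defined by $f$. It is non-constant by Lemma 1.2, and hence finite. We let $\delta$ be the largest number of points in a fiber of $\mu$.

**Lemma 2.4.** *For each $\alpha\in\mathcal C_d$, the elements $\beta\in\mathcal C_d$ for which $X_\beta$ is biholomorphic to $X_\alpha$ form at most $\delta$ orbits under simultaneous conjugation by $S_d$.*

*Proof.* Let $\Phi:X_\alpha\to X_\beta$ be an isomorphism. Both base curves have genus greater than $g$, so a curve of genus $g$ has no non-constant morphism to either of them. Thus $\Phi$ and $\Phi^{-1}$ carry fibers to fibers, and $\Phi$ induces an isomorphism $\iota:B_\alpha\to B_\beta$. The covering $q=p_\beta\circ\iota:B_\alpha\to B$ is isomorphic to $p_\beta$ and satisfies

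$$\mu\circ q=\mu\circ p_\alpha.\tag{2.1}$$

At most $\delta$ morphisms $q:B_\alpha\to B$ satisfy (2.1). Indeed, any finitely many distinct solutions take distinct values at a general point $b\in B_\alpha$, and these values lie in the fiber $\mu^{-1}(\mu(p_\alpha(b)))$.

So the coverings $p_\beta$ in question fall into at most $\delta$ isomorphism classes. If two of them are isomorphic, then so are their restrictions to $P$, and the corresponding pairs of permutations are simultaneously conjugate. $\square$

### 2.3. Proof of the Main Theorem.

By Lemma 4.2, the set $\mathcal C_d$ has at least $2(d-1)!/(d(d+1))$ orbits under conjugation. By Lemma 2.4, there are therefore at least $2(d-1)!/(\delta d(d+1))$ pairwise non-isomorphic surfaces among the $X_\alpha$. For these surfaces, assertion (1) follows from Lemma 1.2 and Proposition 1.3. Assertion (2) follows from Corollary 1.4. Assertions (3) and (4) are Lemma 2.3. $\square$

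**Corollary 2.5.** *There are a constant $c>0$ and a sequence of closed aspherical symplectic four-manifolds, with Euler numbers $\chi\to\infty$, such that each is the canonical symplectic manifold of at least $\chi^{c\chi}$ surfaces of general type. No two of these surfaces are deformation equivalent, even after complex conjugation.*

*Proof.* We have $\chi(X_\alpha)=d\,\chi(X)$. The logarithm of the bound in the Main Theorem is $d\log d-O(d)$. Identifying complex conjugate classes divides the count by at most two. So any positive $c<1/\chi(X)$ works for all large odd $d$. $\square$

## 3. Proof of the key Lemmas

We first construct an admissible system in which the six maps fold an essential curve onto disjoint arcs. The two Lemmas are then obtained by passing to étale coverings of the base.

### 3.1. An admissible system with a folded geodesic.

Let $\mathbb H$ be the hyperbolic plane and let $\Delta\subset PSL_2(\mathbb R)$ be the triangle group of signature $(4,4,4)$. We identify $\mathbb H/\Delta$ with $\mathbb P^1$ so that the branch points are $0,1,\infty$. Then $\Delta$ is a quotient of the free group $\pi_1(\mathbb P^1\setminus\{0,1,\infty\})$. We fix free generators $\tilde a,\tilde b$ of this group, with images $a,b\in\Delta$.

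The involution $z\mapsto1-z$ lifts to an element $\tau\in PSL_2(\mathbb R)$, and $\Delta^+=\langle\Delta,\tau\rangle$ contains $\Delta$ with index two. Let $\ell\subset\mathbb H$ be a closed arc that maps homeomorphically onto the segment $[0,1]$. We put

$$(w_0,w_1,w_2,w_3,w_4,w_5)=(1,1,a,b,1,\tau).$$

**Lemma 3.1.** *There are an element $h\in\Delta$ and a torsion free subgroup $\Pi\subset\Delta$, normal and of finite index in $\Delta^+$, such that the elements $g_j=h^jw_j$, $0\le j\le5$, act on the curve $C=\mathbb H/\Pi$ with the following properties.*

1. *For $i\ne j$ and every $x\in C$ we have $g_i(x)\ne g_j(x)$.*
2. *The six arcs $g_j(\ell)$ project to pairwise disjoint embedded arcs in $C$.*

*Proof.* Since $\Delta$ is cocompact, the pairs of fixed points of its hyperbolic elements are dense in $\partial\mathbb H\times\partial\mathbb H$. We can therefore choose a hyperbolic $h_0\in\Delta$ such that none of the elements $w_jw_i^{-1}$ sends the attracting fixed point of $h_0$ to its repelling fixed point.

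Take a basis in which $h_0=\operatorname{diag}(\lambda,\lambda^{-1})$ with $\lambda>1$. Our choice means that the upper left entry of each $w_jw_i^{-1}$ is non-zero. Hence the trace of $h_0^kw_jw_i^{-1}$ tends to infinity in absolute value as $k\to+\infty$.

Put $h=h_0^k$ with $k$ large. For $i<j$, the element $g_jg_i^{-1}$ is conjugate to $h^{j-i}w_jw_i^{-1}$, so it is hyperbolic. By proper discontinuity, $h^{j-i}w_j(\ell)$ is disjoint from $w_i(\ell)$ when $k$ is large. Thus the six arcs $g_j(\ell)$ are disjoint in $\mathbb H$. Let $E$ be their union.

The group $\Delta^+$ is residually finite and virtually torsion free. So it has a torsion free normal subgroup $\Pi\subset\Delta$ of finite index that avoids the following finitely many non-trivial elements: the powers $(g_jg_i^{-1})^8$ for $i<j$, and the elements $s\ne1$ with $s(E)\cap E\ne\emptyset$. Avoiding the latter gives (2).

An element of finite order in $\Delta^+$ has its square in $\Delta$, so its order divides $8$. If $g_jg_i^{-1}$ had a fixed point on $C$, its coset modulo $\Pi$ would contain an element of finite order. Its eighth power would then lie in $\Pi$. This proves (1). $\square$

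Let $\operatorname{Conf}_6(F)\subset F^6$ be the space of ordered sextuples of distinct points. An admissible system defines a map $\varphi=(\varphi_0,\dots,\varphi_5):B\to\operatorname{Conf}_6(F)$.

**Lemma 3.2.** *There are an admissible system and a homotopically non-trivial simple closed curve $\gamma\subset B$ such that $\varphi|_\gamma$ is null-homotopic in $\operatorname{Conf}_6(F)$.*

*Proof.* We keep the notation of Lemma 3.1. The curve $C$ has genus at least two. Let $V_0$ and $V_1$ be the sets of points of $C$ over $0$ and over $1$. The automorphisms $g_0,\dots,g_4$ preserve each of these sets, while $g_5$ exchanges them. Each of the six disjoint arcs has one end in $V_0$ and the other in $V_1$, and meets these sets nowhere else. In particular $V_0$ has more than one point.

We first construct $F$. Let $\pi:F\to C$ be the branched covering defined by

$$\pi_1(C\setminus V_0)\longrightarrow H_1(C\setminus V_0,\mathbb Z/2).$$

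A small loop around a point of $V_0$ has non-zero image. So $\pi$ has local degree two at every point over $V_0$ and is étale elsewhere. The kernel of this homomorphism is a characteristic subgroup, so every element of $\Delta/\Pi$ lifts to $F$. Hence $F\to\mathbb P^1$ is Galois, and it is branched only over $0,1,\infty$. Let $G$ be its group.

A $G$-invariant holomorphic quadratic differential on $F$ descends to a quadratic differential on $\mathbb P^1$ with at most simple poles at three points, and so it vanishes. By Serre duality, $H^1(F,T_F)^G=0$.

For a suitable choice of base points, the surjection $\langle\tilde a,\tilde b\rangle\to\Delta/\Pi$ factors through a surjection onto $G$. Choose a word $\tilde h$ in $\tilde a,\tilde b$ that represents $h$, and let $t_1,\dots,t_4\in G$ be the images of

$$\tilde h,\qquad\tilde h^2\tilde a,\qquad\tilde h^3\tilde b,\qquad\tilde h^4.$$

These elements generate $G$, and $\pi\circ t_j=g_j\circ\pi$.

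We next construct $B$. Consider the fiber product

$$\{(x,y)\in F\times F\mid\pi(y)=g_5(\pi(x))\}$$

of the two coverings $\pi$ and $g_5^{-1}\circ\pi$ of $C$. Their branch loci are $V_0$ and $V_1$. These are disjoint, so the fiber product is smooth. Let $B$ be one of its connected components, and define

$$\varphi_0(x,y)=x,\qquad\varphi_j(x,y)=t_j(x)\quad(1\le j\le4),\qquad\varphi_5(x,y)=y.$$

The map $r=\pi\circ\varphi_0:B\to C$ has local degree two over $V_0\cup V_1$ and is étale elsewhere. By construction,

$$\pi\circ\varphi_j=g_j\circ r,\qquad0\le j\le5.\tag{3.1}$$

We check that this system is admissible. The first condition follows from (3.1) and Lemma 3.1(1), and the second was proved above. For the third, $R_0$ and $R_5$ are the reduced preimages under $r$ of $V_1$ and $V_0$ respectively, so they are disjoint. Let $N$ be the degree of $B\to\mathbb P^1$. Its local degrees over $0,1,\infty$ are $8,8,4$, and so

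$$\deg(R_0+R_5)=\frac N4<\frac N2=2g(B)-2.$$

It remains to find $\gamma$. Let $\bar\ell\subset C$ be the image of $\ell=g_0(\ell)$. The map $r$ has local degree two over the ends of $\bar\ell$ and is étale over its interior. Thus $r^{-1}(\bar\ell)$ is a disjoint union of circles. Let $\gamma$ be one of them.

The hyperbolic metric of $B$ is the pull back of the hyperbolic metric of the orbifold $\mathbb P^1$ with signature $(8,8,4)$. The segment $[0,1]$ is geodesic for this metric, since it is fixed by complex conjugation. At a point of $\gamma$ over an end of $\bar\ell$, the two branches of $\gamma$ are exchanged by the local involution of $r$. This involution is an isometry, so it is a half turn. Hence $\gamma$ is a closed geodesic, and in particular it is homotopically non-trivial.

By (3.1), $\varphi_j(\gamma)$ lies in a connected component $I_j$ of $\pi^{-1}(g_j(\bar\ell))$. The arc $g_j(\bar\ell)$ meets the branch locus of $\pi$ in exactly one of its ends. Hence $I_j$ is an arc, consisting of two lifts joined at that end. By Lemma 3.1(2), the arcs $I_0,\dots,I_5$ are pairwise disjoint. Therefore $\varphi(\gamma)$ lies in the contractible subset $I_0\times\dots\times I_5$ of $\operatorname{Conf}_6(F)$. $\square$

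### 3.2. Proof of Lemma 2.1.

We start with the system of Lemma 3.2. Its properties persist if we replace $B$ by a connected finite étale covering and $\gamma$ by a component of its preimage. By Lemma 4.1 we may assume that $\gamma$ is non-separating. It stays non-separating under further replacements of this kind, because the homology class of the new curve pushes forward to a non-zero multiple of the class of the old one.

We first arrange that $D$ has a square root. Decompose its class according to

$$H^2(B\times F,\mathbb Z)=H^2(B,\mathbb Z)\oplus\big(H^1(B,\mathbb Z)\otimes H^1(F,\mathbb Z)\big)\oplus H^2(F,\mathbb Z).$$

The last component has degree six. The first two components become divisible by two when we replace $B$ by the covering with group $H_1(B,\mathbb Z/2)$. After this replacement, the Lefschetz theorem on $(1,1)$-classes and the divisibility of $\operatorname{Pic}^0$ give a line bundle $L$ with $L^{\otimes2}\cong\mathcal O(D)$.

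Let $A$ be an annular neighborhood of $\gamma$. Since $\varphi|_A$ is null-homotopic, the isotopy extension theorem gives a diffeomorphism of $A\times F$ over $A$ that carries $D$ to six constant sections. Let $F^\circ\subset F$ be the complement of the corresponding six points. Away from the branch locus, the double cover over $A\times F$ is classified by an element of

$$H^1(A\times F^\circ,\mathbb Z/2)=H^1(A,\mathbb Z/2)\oplus H^1(F^\circ,\mathbb Z/2).$$

Because $\gamma$ is non-separating, the restriction $H^1(B,\mathbb Z/2)\to H^1(A,\mathbb Z/2)$ is surjective. Thus, by tensoring $L$ with a two-torsion line bundle from $B$, we can make the first component of this element zero. The double cover over $A\times F$ is then pulled back from a branched double cover of $F$. So for this choice of $L$ the admissible fibration $f:X\to B$ has trivial monodromy along $\gamma$.

We now apply Lemma 4.1 once more. After a further étale base change, $B$ contains two disjoint simple closed curves along which the monodromy is trivial and whose union has connected complement. Join them by an embedded arc whose interior misses both, and let $P$ be a closed regular neighborhood of the resulting graph. Then $P$ is a pair of pants. Let $\gamma_1$ and $\gamma_2$ be its boundary circles parallel to the two curves.

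The monodromy is trivial on $\pi_1(P)$. A collar neighborhood of $P$ retracts onto a graph, so the bundle is trivial over it. Since $B\setminus(\gamma_1\cup\gamma_2)$ is connected, the classes of $\gamma_1$ and $\gamma_2$ are part of a basis of $H_1(B,\mathbb Z)$. This gives $\theta$ and completes the proof. $\square$

### 3.3. Proof of Lemma 2.2.

Let $f:X\to B$, $P$ and $\theta$ be as in Lemma 2.1. Let $U$ be an open collar neighborhood of $P$ with an orientation preserving trivialization $f^{-1}(U)\cong U\times\Sigma$. Since $K_X$ is ample, for some $\epsilon>0$ there is a Kähler form $\omega_0$ in the class

$$c_1(K_X)-\epsilon f^*[\mathrm{pt}].$$

We first make $\omega_0$ a pull back from $\Sigma$ over $P$. The vertical tangent bundle over $U$ is the pull back of $T\Sigma$, and $H^2(U,\mathbb R)=0$. So the restriction of $[\omega_0]$ to $U\times\Sigma$ is pulled back from $\Sigma$. Hence on $U\times\Sigma$ we have

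$$\omega_0=\nu+d\zeta,$$

where $\nu$ is an area form on $\Sigma$ of total area $2g-2$ and $\zeta$ is a one-form. Choose a smooth function $\kappa:B\to[0,1]$ with compact support in $U$ that equals $1$ near $P$, and put

$$\omega_t=\omega_0-t\,d\big((f^*\kappa)\zeta\big),\qquad0\le t\le1.$$

These closed forms are cohomologous, and they agree with $\omega_0$ outside $f^{-1}(\operatorname{supp}\kappa)$. We have $\omega_1=\nu$ over $P$. On the fiber over a point of $U$, the form $\omega_t$ restricts to $(1-t\kappa)\omega_0+t\kappa\nu$. So $\omega_t$ is positive on every fiber.

For any two-form $\sigma$ on $B$,

$$(\omega_t+f^*\sigma)^2=\omega_t^2+2\,\omega_t\wedge f^*\sigma.$$

The second term is positive wherever $\sigma$ is positive. The first is positive outside $f^{-1}(\operatorname{supp}\kappa)$. By compactness there is a non-negative two-form $\sigma_0$, with compact support in $U$, such that

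$$\omega_t+f^*\sigma\ \text{ is symplectic for all }t\in[0,1]\text{ and all }\sigma\ge\sigma_0.\tag{3.2}$$

To stay in the canonical class we may add only a form of total area $\epsilon$, which may be less than $\int\sigma_0$. We gain the missing area by passing to a covering. Choose an integer $m$ with

$$m\epsilon>\int_B\sigma_0\qquad\text{and}\qquad m(g(B)-1)+1>g.$$

Let $\hat B\to B$ be the cyclic covering of degree $m$ defined by the intersection number with $\gamma_1$. It is connected because $\gamma_1$ is non-separating. It is trivial over $U$ because every loop in $U$ can be moved off $\gamma_1$. Let $\hat f:\hat X\to\hat B$ be the pull back fibration. We choose one sheet $\hat U$ over $U$ and let $\hat P\subset\hat U$ be the lift of $P$. With the pull back of $\theta$, these data again satisfy Lemma 2.1, and $g(\hat B)>g$.

Let $\hat\omega_t$ be the form on $\hat X$ that equals the pull back of $\omega_t$ over $\hat U$ and the pull back of $\omega_0$ everywhere else. Its class is $c_1(K_{\hat X})-m\epsilon\,\hat f^*[\mathrm{pt}]$. Let $\hat\sigma_0$ be the copy of $\sigma_0$ on $\hat U$, extended by zero. By the choice of $m$, there is an area form $\sigma$ on $\hat B$ of total area $m\epsilon$ with $\sigma>\hat\sigma_0$ everywhere. We put

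$$\Omega_t=\hat\omega_t+\hat f^*\sigma.$$

These forms lie in the class $c_1(K_{\hat X})$. They are symplectic over $\hat U$ by the pointwise estimate behind (3.2). Elsewhere they are the sum of a Kähler form and a closed non-negative $(1,1)$-form, and so they are Kähler there. For the same reason $\Omega_0$ is Kähler on all of $\hat X$. Over $\hat P$ we have $\Omega_1=\sigma+\nu$. This proves Lemma 2.2, and with it the Main Theorem. $\square$

## 4. Appendix

### 4.1. Lifts of a simple closed curve.

**Lemma 4.1.** *Let $\gamma$ be a homotopically non-trivial simple closed curve on a closed connected oriented surface of genus at least two. There is a connected covering of degree three in which the preimage of $\gamma$ consists of three circles, and the union of any two of them has connected complement.*

*Proof.* Cutting along $\gamma$ gives one or two pieces, each of positive genus. In the interior of each piece choose an oriented simple closed curve that does not separate that piece. The intersection number with the sum of the chosen curves defines a homomorphism from the first homology of the surface to $\mathbb Z/3$. It vanishes on $\gamma$ and is surjective on the homology of each piece.

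In the associated covering, $\gamma$ has three lifts and the preimage of each piece is connected. If there is one piece, the complement of all three lifts is already connected. If there are two, their preimages are joined along each of the three lifts, and they remain joined after two of these are removed. $\square$

### 4.2. Products of long cycles.

The following count is classical [Boc]. We include a proof for completeness.

**Lemma 4.2.** *Let $d$ be odd and let $u\in S_d$ be a $d$-cycle. There are exactly $2(d-1)!/(d+1)$ $d$-cycles $v$ such that $uv$ is a $d$-cycle. Consequently $\mathcal C_d$ has at least $2(d-1)!/(d(d+1))$ orbits under simultaneous conjugation.*

*Proof.* The irreducible characters of $S_d$ that do not vanish on a $d$-cycle are those of the hooks $(d-k,1^k)$, $0\le k\le d-1$. Such a character has degree $\binom{d-1}{k}$ and takes the value $(-1)^k$ on a $d$-cycle. By Frobenius' formula, the required number is

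$$\frac{((d-1)!)^2}{d!}\sum_{k=0}^{d-1}(-1)^k\binom{d-1}{k}^{-1}.$$

We have

$$\binom{d-1}{k}^{-1}=\frac d{d+1}\left(\binom dk^{-1}+\binom d{k+1}^{-1}\right),$$

so for odd $d$ the sum telescopes to $2d/(d+1)$. This proves the first assertion. The second follows because the centralizer of $u$ has order $d$. $\square$
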